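\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Cok}{Cok}
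\DeclareMathOperator{\Char}{char}
\newcommand{\Proof}{\noindent\textsl{Proof.} }
\newcommand{\Qed}{\hfill$\square$\bigskip}

\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lm}[theo]{Lemma}
\numberwithin{equation}{section}

\title{THE CLASSICAL MAIN CONJECTURE FOR IMAGINARY QUADRATIC FIELDS AT ALL PRIMES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k$ be an imaginary quadratic field, $p$ any prime number, and $K/k$ any finite abelian extension.
For a $\Z_p^d$-extension $k_\infty/k$, the classical main conjecture compares, character by character, the class groups and the units modulo elliptic units in $Kk_\infty$.
We prove it for the $\Z_p^2$-extension and for all but finitely many $\Z_p$-extensions, by showing that their $\mu$-invariants vanish, whether $p$ is split, inert or ramified.
For every $\Z_p$-extension we prove it after inverting $p$, and under a condition which always holds in the cyclotomic case we prove a modified form of it exactly.
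We also show that the original form is false for the anticyclotomic extension, and that for the cyclotomic extension it is equivalent to Iwasawa's conjecture $\mu=0$ for the abelian extensions of $k$.
\end{abstract}

\section{Introduction.}

Let $k\subset\C$ be an imaginary quadratic field and let $p$ be an arbitrary prime number.
It may be split, inert or ramified in $k$, and it may be $2$ or $3$.
Write $\tilde k$ for the $\Z_p^2$-extension of $k$.
We consider a $\Z_p^d$-extension $k_\infty/k$, with $d\in\{1,2\}$, and an abelian extension $K_\infty/k$ which has finite degree over $k_\infty$.
Put $G:=\Gal(K_\infty/k_\infty)$, and fix a splitting $G_\infty:=\Gal(K_\infty/k)=G\times\Gamma$ with $\Gamma\simeq\Z_p^d$.
The fixed field of $\Gamma^{p^n}$ is called $K_n$, and $\La:=\Z_p[[G_\infty]]$.
When $d=1$ we put $T:=\gamma-1$ for a topological generator $\gamma$ of $\Gamma$.

Let $A_n$ be the $p$-class group of $K_n$.
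Let $\cE_n$ and $\cC_n$ be the tensor products with $\Z_p$ of its unit group and of its group of elliptic units, the latter being defined as in \cite{V} (see section \ref{secell}).
Their limits under the norm maps are $\La$-modules $A_\infty$, $\cE_\infty$ and $\cC_\infty$.
The module $A_\infty$ is finitely generated and torsion over $\Z_p[[\Gamma]]$ by \cite{Gr}, and $\mu(A_\infty)$ denotes the exponent of $p$ in its characteristic ideal.

For a character $\chi:G\to\C_p^\times$, let $\Z_p(\chi)$ be the ring generated over $\Z_p$ by its values, let $\fu_\chi$ be a uniformizer of this ring, and put $\La_\chi:=\Z_p(\chi)[[\Gamma]]$.
A $\La$-module $Y$ has a $\chi$-quotient and a $\chi$-part,
\[Y_\chi:=\Z_p(\chi)\otimes_{\Z_p[G]}Y,\qquad Y^\chi:=\Hom_{\Z_p[G]}(\Z_p(\chi),Y).\]
Both are $\La_\chi$-modules, and $\Char$ stands for the characteristic ideal over $\La_\chi$.
By the classical main conjecture for $(K_\infty,\chi)$ we mean the equality
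\begin{equation}\label{MC}
\Char(A_{\infty,\chi})=t_\chi\cdot\Char\big((\cE_\infty/\cC_\infty)_\chi\big).
\end{equation}
Here $t_\chi:=1$, except that $t_\chi:=T$ when $d=1$, $\chi$ is trivial and two primes of $k$ ramify in $k_\infty$.
In that case the extension $\tilde k/k_\infty$ accounts for an extra zero on the left.

We say that $K_\infty$ is \emph{admissible} if each prime of $k$ which splits completely in $k_\infty$ has ramification index prime to $p$ in $K_\infty/k$.
This is automatic if $p\nmid\#G$, if $k_\infty$ contains the cyclotomic $\Z_p$-extension, or if $p$ splits and only one prime ramifies in $k_\infty$.
We refer to this last $k_\infty$ as a split prime extension.

Our purpose is to find the range of validity of (\ref{MC}).
Rubin \cite{R91,R94} obtained the first main conjectures of this kind, for $p$ dividing neither $\#G$ nor $\#\cO_k^\times$; complements at inert and ramified primes are in \cite{HP} and \cite{BKNO}.
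When $p\mid\#G$, the equality (\ref{MC}) has to our knowledge been studied only for split prime extensions.
There, after work of Bley \cite{B}, Vigui\'e \cite[Theorem 1.1]{V} proved it for $p\geq5$, and proved a divisibility up to a power of $\fu_\chi$ for $p\in\{2,3\}$.
These two primes were pursued in \cite{V2}, \cite{OV} and \cite{Mu}.
The exact results rest on the vanishing of $\mu$ in split prime extensions, due to Gillard \cite{Gi} and Schneps \cite{Sc} for $p\geq5$ and to Oukhaba and Vigui\'e \cite{OV} in general.
Johnson-Leung and Kings \cite{JLK} proved a cohomological two-variable main conjecture for every $p$, which essentially gives (\ref{MC}) for $d=2$ after inverting $p$.
For non-split $p$ dividing the degree, their equivariant theorem, like that of Bullach and Hofer \cite{BH}, takes the vanishing of a $\mu$-invariant as a hypothesis.

\begin{theo}\label{main}
For all $k$, $p$ and $K_\infty$, the module $\cE_\infty/\cC_\infty$ is finitely generated and torsion over $\Z_p[[\Gamma]]$, and the following hold for every $\chi$.

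$\mathrm{(i)}$ If $d=2$, then (\ref{MC}) is true.

$\mathrm{(ii)}$ If $d=1$, then (\ref{MC}) is true in $\La_\chi[1/p]$.

$\mathrm{(iii)}$ If $d=1$ and $K_\infty$ is admissible, then
\[\Char(A_{\infty,\chi})=t_\chi\cdot\Char\big((\cE_\infty/\cC_\infty)^\chi\big).\]
If moreover the $p$-Sylow subgroup of $G$ is cyclic, or $\mu(A_\infty)=0$, then (\ref{MC}) is true.
\end{theo}

\begin{theo}\label{mu}
Let $K/k$ be a finite abelian extension and $p$ any prime.
Then $\mu(A_\infty)=0$ for $K_\infty=K\tilde k$.
For all but finitely many $\Z_p$-extensions $k_\infty/k$, the field $K_\infty=Kk_\infty$ is admissible and has $\mu(A_\infty)=0$, so that it satisfies (\ref{MC}) for every $\chi$.
\end{theo}

One would like to have (\ref{MC}) with no restriction at all.
The last theorem disproves this, and identifies the obstruction in the admissible case.

\begin{theo}\label{sharp}
Let $k$ and $p$ be arbitrary, and let $k_\infty/k$ be a $\Z_p$-extension.

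$\mathrm{(i)}$ The equality (\ref{MC}) holds for all admissible $K_\infty\supseteq k_\infty$ and all $\chi$ if and only if $\mu(A_\infty)=0$ for all admissible $K_\infty\supseteq k_\infty$.

$\mathrm{(ii)}$ Let $k_\infty$ be anticyclotomic and $\chi$ trivial.
As $K_\infty$ varies with $\#G=p$, the exponent of $p$ is unbounded on the left of (\ref{MC}) and bounded on the right.
In particular (\ref{MC}) is false in general.
\end{theo}

For the cyclotomic extension, the second condition in (i) is Iwasawa's conjecture $\mu=0$ for the abelian extensions of $k$.
We do not prove that conjecture.

Euler systems enter only through the theorem of \cite{JLK}.
The source of Theorem \ref{mu} is the independence result of section \ref{secind}.
It follows the method of Sinnott \cite{Si}, which Gillard and Schneps carried over to ordinary elliptic curves.
We apply it to the units rather than to a $p$-adic $L$-function, and this allows supersingular reduction.
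The use of $\mu=0$ at the primes of $\La$ above $p$ goes back to Burns and Greither \cite{BG}.
For Theorem \ref{sharp} (i) we deform $K_\infty$ by tamely ramified characters, and compare the result with a divided power algebra.
Part (ii) uses Iwasawa's construction \cite{Iw} of large $\mu$-invariants.

\section{Galois cohomology.}\label{seccoh}

The ring $\La$ is reduced and Cohen--Macaulay.
The letter $\fq$ always denotes a prime of $\La$ of height one, and $\lg_\fq Y$ is the length of $Y_\fq$ over $\La_\fq$.
If $\#G\notin\fq$, then $\La_\fq$ is a discrete valuation ring.
If $p\in\fq$, then $\fq$ is generated by a maximal ideal of $\Z_p[G]$, and $\La/\fq=\F[[\Gamma]]$ with $\F$ a finite field.
Hence
\begin{equation}\label{unit}
\sigma-a\notin\fq\qquad\text{if }p\in\fq,\ \sigma\in G_\infty\setminus G,\ a\in\Z.
\end{equation}

For a finite prime $v$ of $k$, let $I_v\subseteq D_v\subseteq G_\infty$ be its inertia and decomposition groups, let $\sigma_v$ be a Frobenius element, and put $\cY_v:=\Z_p[[G_\infty/D_v]]$.
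By class field theory $D_v$ is open when $v\mid p$.
We write $S(k_\infty)\subseteq S(K_\infty)$ for the sets of primes of $k$ ramified in $k_\infty$ and in $K_\infty$.

Let $S$ be a finite set of finite primes containing $S(K_\infty)$ and the primes above $p$.
Let $k_S/k$ be the maximal extension unramified outside $S$, with group $\cG_S$.
Let $\La^\#$ be $\La$ with $\tau\in\cG_S$ acting as $\tau^{-1}$, and set
\[H^i:=H^i(\cG_S,\La^\#(1))=\varprojlim H^i(\cO_{K_n}[1/S],\Z_p(1)).\]
By Kummer theory $H^1=\varprojlim\Z_p\otimes\cO_{K_n}[1/S]^\times$, which we write additively.
Let $A'_\infty$ be the limit of the $p$-class groups of the rings $\cO_{K_n}[1/S]$, and let $S_f$ be the set of $v\in S$ of finite residue degree in $K_\infty/k$.
We have the usual exact sequences
\begin{gather}
0\to A'_\infty\to H^2\to\bigoplus_{v\in S}\cY_v\to\Z_p\to0,\label{H2}\\
0\to\cE_\infty\to H^1\to\bigoplus_{v\in S_f}\cY_v\to A_\infty\to A'_\infty\to0.\label{H1}
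\end{gather}

An \emph{auxiliary prime} is a prime $\fa\notin S$ not dividing $6$.
The element $j_\fa:=N\fa-\sigma_\fa$ is not a zero divisor in $\La$.

\begin{lm}\label{matrix}
For each auxiliary prime $\fa$ there are a matrix $M:\La^{r+1}\to\La^r$ and an exact sequence
\begin{equation}\label{seqM}
0\to\Ker M\to H^1\to\La/(j_\fa)\to\Cok M\to H^2\to0.
\end{equation}
For an infinite subextension $K'_\infty/k$ of $K_\infty/k$ one may take the image of $M$, and the induced map on $H^1$ is the norm.
\end{lm}

\Proof
Let $C$ be the mapping fibre of the restriction
\[R\Gamma(\cG_S,\La^\#(1))\longrightarrow R\Gamma(\cO_k/\fa,\La^\#(1)).\]
These complexes are perfect and commute with change of coefficients \cite[1.6.5]{FK}.
The only cohomology of the second one is $\La/(j_\fa)$, in degree $1$.
Over any residue field of $\La$ at a maximal ideal, $C$ has cohomology only in degrees $1$ and $2$, because restriction is injective on $H^0$ and $\cG_S$ has $p$-cohomological dimension at most $2$.
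By Tate's Euler characteristic formula the first dimension exceeds the second by one.
So $C$ is represented by a complex $\La^{r+1}\to\La^r$ in degrees $1$ and $2$, and (\ref{seqM}) is the long exact sequence.
\Qed

Let $\Delta\in\Ker M\subseteq H^1$ be the vector of signed maximal minors of $M$.
Suppose that $\La\to R$ is a morphism to a discrete valuation ring and that $\Cok M_R$ has finite length.
The theory of elementary divisors shows that $\Delta\neq0$ in $R^{r+1}$ and that
\begin{equation}\label{smith}
\lg_R(\Ker M_R/R\Delta)=\lg_R\Cok M_R.
\end{equation}
Together with (\ref{seqM}) this gives, when $\#G\notin\fq$ and $\lg_\fq H^2<\infty$,
\begin{equation}\label{indexDelta}
\lg_\fq(H^1/\La\Delta)=\lg_\fq H^2+\lg_\fq\La/(j_\fa).
\end{equation}

Let $W\subseteq\cE_\infty$ be the limit of the groups of $p$-power roots of unity of the $K_n$.
Let $J\subseteq\La$ be the ideal generated by the $\kappa(\tau)-\tau$ for $\tau\in\cG_S$, where $\kappa$ is the cyclotomic character.
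Then $\La/J$ is a quotient of $\Z_p$, and the $j_\fa$ generate $J$ by the \v Cebotarev theorem.

\begin{lm}\label{torsion}
$\mathrm{(i)}$ If $d=2$, then $H^1$ is torsion-free.

$\mathrm{(ii)}$ Given $\fq$, one can choose $\fa$ so that $j_\fa$ generates $J_\fq$.
The torsion submodule of $H^1_\fq$ is then $W_\fq\simeq\La_\fq/(j_\fa)$.
It is zero unless $d=1$, $\mu_{p^\infty}\subset K_\infty$ and $\fq=J$.
\end{lm}

\Proof
By (\ref{seqM}) the torsion of $H^1$ embeds in $\La/(j_\fa)$ for every $\fa$, so $J$ kills it.
The associated primes of $\La/(j_\fa)$ have height one, and if $d=2$ none of them contains $J$.
This proves (i).
If $J\not\subseteq\fq$, choose $j_\fa\notin\fq$, and (ii) is clear.
Otherwise $d=1$, $\fq=J$, $\La/J=\Z_p$ and $\mu_{p^\infty}\subset K_\infty$.
Then some $j_\fa$ is a uniformizer of $\La_\fq$, and $W\simeq\Z_p(1)$ has length one at $\fq$.
\Qed

\section{Elliptic units.}\label{secell}

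For an ideal $\fm\neq(0),(1)$ of $\cO_k$, let $k(\fm)$ be the ray class field and $w_\fm$ the order of the kernel of $\cO_k^\times\to(\cO_k/\fm)^\times$.
For $\fb$ prime to $6\fm$, put $\psi_{\fm,\fb}:=\psi(1;\fm,\fb^{-1}\fm)\in k(\fm)^\times$, where $\psi$ is Robert's elliptic function \cite{Ro}.
Given a finite abelian extension $F/k$, the roots of unity of $F$ and the norms $N_{k(\fm)/k(\fm)\cap F}(\psi_{\fm,\fb})$ generate a Galois module $\Psi_F$.
The group of elliptic units of $F$ is $\Psi_F\cap\cO_F^\times$.
We use the following standard properties (see \cite[II.2]{dS}, \cite[\S15]{Ka} and \cite[section 3]{V}), in which $\sigma_\fb$ is the Artin symbol.

\medskip
(a) $\psi_{\fm,\fb}$ is a unit unless $\fm$ is a power of a prime $v$.
In that case it is a unit outside $v$ and has the same valuation at all primes above $v$; this valuation is nonzero if $\fb\neq(1)$.

(b) If $w_\fm=1$ and $v\nmid\fb$ is prime, the norm of $\psi_{\fm v,\fb}$ to $k(\fm)$ is $\psi_{\fm,\fb}$ when $v\mid\fm$, and $\psi_{\fm,\fb}^{1-\sigma_v^{-1}}$ otherwise.

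(c) $\psi_{\fm,\fb}^{N\fc-\sigma_\fc}=\psi_{\fm,\fc}^{N\fb-\sigma_\fb}$.
\medskip

Let $\Sigma\supseteq S(k_\infty)$ be a finite set of primes, and let $\fb$ be prime to $6$ and to $\Sigma$.
Let $K_n^\Sigma$ be the largest subextension of $K_n/k$ unramified outside $\Sigma$.
Take for $\fm$ a high power of $\prod_{v\in\Sigma}v$.
By (b), the norm of $\psi_{\fm,\fb}$ to $K_n^\Sigma$ is independent of $\fm$.
Since $I_v\subseteq G$ for $v\notin\Sigma$, these elements form a norm-compatible sequence in the fields $K_n$.
We call it $z_{\Sigma,\fb}\in H^1$.
For $v\notin\Sigma$ prime to $\fb$, property (b) gives
\begin{equation}\label{dist}
(1-\sigma_v^{-1})z_{\Sigma,\fb}\in\La z_{\Sigma\cup\{v\},\fb},
\end{equation}
and the left side equals $z_{\Sigma\cup\{v\},\fb}$ if $v\notin S(K_\infty)$.
The element $z_{S,\fa}$ is compatible with norms to infinite subextensions of $K_\infty/k$.
Let $Z\subseteq H^1$ be the $\La$-module generated by $W$ and all the $z_{\Sigma,\fb}$.

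\begin{pr}\label{CZ}
We have $\cC_\infty=Z\cap\cE_\infty$.
The quotient $Z/\cC_\infty$ is zero if $\#S(k_\infty)=2$, and is the trivial module $\Z_p$ if $\#S(k_\infty)=1$.
\end{pr}

\Proof
Let $\Psi'_n\subseteq\Psi_{K_n}$ be the Galois module generated by the roots of unity and the $n$-th components of the $z_{\Sigma,\fb}$.
It consists of $S$-units.
Put $Z_n:=\Z_p\otimes\Psi'_n$.
Then $Z=\varprojlim Z_n$ by compactness, and $Z_n\cap\cE_n\subseteq\cC_n$ by flatness of $\Z_p$.
Thus $Z\cap\cE_\infty\subseteq\cC_\infty$.

Conversely, consider a generator $N_{k(\fm)/k(\fm)\cap K_m}(\psi_{\fm,\fb})$ of $\Psi_{K_m}$.
If $w_\fm=1$ and the support $\Sigma$ of $\fm$ contains $S(k_\infty)$, it is a norm from $K_m^\Sigma$ of the $m$-th component of $z_{\Sigma,\fb}$, so it lies in $\Psi'_m$.
Otherwise it is fixed by $I_v\cap\Gamma$ for some $v\in S(k_\infty)$, or $\fm$ is one of the finitely many ideals with $w_\fm>1$.
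In both cases it is fixed by a member of a finite family of infinite closed subgroups of $\Gamma$ which does not depend on $m$.
Hence, given $n$ and $e$, for large $m$ the norms to $K_n$ of all these remaining generators are $p^e$-th powers in $K_n$.
The norm of an elliptic unit of $K_m$ is then an element of $\Psi'_n$ times a $p^e$-th power, necessarily that of an $S$-unit.
Letting $e$ grow, we see that $\cC_\infty$ projects into $Z_n$.
So $\cC_\infty\subseteq Z$.

If $\#S(k_\infty)=2$, then $Z\subseteq\cE_\infty$ by (a).
If $S(k_\infty)=\{v\}$, then $I_v$ is open, and by (a) the valuation map in (\ref{H1}) sends $Z$ onto a nonzero submodule of $\cY_v^{G_\infty}\simeq\Z_p$.
\Qed

\begin{lm}\label{gen}
Suppose that $(\cY_v)_\fq=0$ for all $v\in S(K_\infty)\setminus S(k_\infty)$, and choose $\fa$ as in Lemma \ref{torsion} $\mathrm{(ii)}$.
Then $Z_\fq=W_\fq+\La_\fq\,z_{S(K_\infty),\fa}$.
\end{lm}

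\Proof
By the case of equality in (\ref{dist}), only the $z_{\Sigma,\fb}$ with $\Sigma\subseteq S(K_\infty)$ are needed.
By (c) we have $j_\fa z_{\Sigma,\fb}=(N\fb-\tau)z_{\Sigma,\fa}$, where $\tau\in G_\infty$ lifts the Artin symbol of $\fb$ in $\bigcup_nK_n^\Sigma$.
If $j_\fa\in\fq$, this field contains $\mu_{p^\infty}$, so $N\fb-\tau\in J$.
In all cases $j_\fa$ divides $N\fb-\tau$ in $\La_\fq$, and Lemma \ref{torsion} gives $z_{\Sigma,\fb}\in W_\fq+\La_\fq z_{\Sigma,\fa}$.

Now let $v\in S(K_\infty)\setminus\Sigma$.
The module $\La z_{\Sigma,\fa}/(1-\sigma_v^{-1})\La z_{\Sigma,\fa}$ is a quotient of $\cY_v$, so it vanishes at $\fq$.
By (\ref{dist}) we get $z_{\Sigma,\fa}\in\La_\fq z_{\Sigma\cup\{v\},\fa}$, and we conclude by induction.
\Qed

\section{Independence of elliptic units modulo $p$-th powers.}\label{secind}

\begin{pr}\label{indep}
Let $\fp$ be any prime of $k$ above $p$, let $\ff$ be an ideal prime to $\fp$ with $w_\ff=1$, and let $\fa\nmid6p\ff$ be a prime.
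Put $\cH:=\Gal(k(\ff\fp^\infty)/k)$.
Let $\lambda=\sum\lambda_\sigma\sigma$ be an element of the abstract group ring $\Z[\cH]$ which is not divisible by $p$.
Then for some $n\geq1$, the unit $\psi_{\ff\fp^n,\fa}^\lambda$ is not a $p$-th power in $k(\ff\fp^n)$.
\end{pr}

\Proof
We assume that all these units are $p$-th powers.

\medskip
\noindent\textsl{Step 1: a relation in characteristic $p$.}
We recall some facts on complex multiplication (\cite[II.1]{dS}, \cite[\S15]{Ka}).
The pair $(\C/\ff,1)$, with its action of $\cO_k$, has a canonical model $(E,P)$ over $F:=k(\ff)$, with good reduction outside $\ff$.
If $Q$ generates $E[\fp^n]$, then $F(Q)=k(\ff\fp^n)$, and this is the field of moduli of $(E,P+Q)$ over $k$.
The function $\psi(\,\cdot\,;\ff,\fa^{-1}\ff)$ is a rational function $\theta$ on $E$, defined over $F$, with divisor $N\fa\,(0)-\sum_{R\in E[\fa]}(R)$.

Fix an embedding $\bar k\subset\C_p$ inducing $\fp$, and let $\cO'$ be the ring of integers of the completion of $F$.
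The formal group $\hat E$ over $\cO'$, with parameter $t$, is a relative Lubin--Tate group for $k_\fp$, and its torsion is $E[\fp^\infty]$.
In particular the completion of $F(Q)$ is totally ramified over that of $F$, with uniformizer $t(Q)$.

Choose a generator $\pi\equiv1\bmod\ff$ of a positive power of $\fp$.
The point $Q_n:=\pi^{-n}-1\in\C/\ff$ generates $E[\pi^n]$, and $\psi_{\ff\pi^n,\fa}=\theta(P+Q_n)$ by homogeneity of $\psi$.
For $\sigma\in\cH$, the map $Q\mapsto Q^\sigma$ is an $\cO_k$-linear isomorphism $E[\fp^\infty]\to E^\sigma[\fp^\infty]$.
It commutes with $\Gal(\bar k/F)$ because $\cH$ is abelian.
By Tate's theorem on $p$-divisible groups \cite[Theorem 4]{Ta}, it comes from an $\cO_k$-linear isomorphism $\iota_\sigma:\hat E\to\hat E^\sigma$ over $\cO'$.

Reduction is injective on the torsion prime to $\fp$, so $P^\sigma$ does not meet the divisor of $\theta^\sigma$ in the special fibre.
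Also $\theta(P+Q_1)$ is a global unit.
It follows that $\theta^\sigma(P^\sigma+\iota_\sigma(t))\in\cO'[[t]]^\times$, and that $\theta^\sigma$ reduces to a nonzero function whose divisor is the reduction of its own.
The series
\[g(t):=\prod_\sigma\theta^\sigma\big(P^\sigma+\iota_\sigma(t)\big)^{\lambda_\sigma}\]
takes the value $\psi_{\ff\pi^n,\fa}^\lambda$ at $t(Q_n)$.
By assumption this is a $p$-th power in $\cO'[t(Q_n)]$.
Modulo $\fp$ this ring is $(\cO'/\fp\cO')[t]/(t^{e_n})$, with $e_n\to\infty$.
So the reduction of $g$ is a $p$-th power modulo every power of $t$, and its derivative is zero.

We now work over $\bar\F_p$.
Let $E_\sigma$ be the reduction of $E^\sigma$; we keep the notation $P^\sigma$ and $\iota_\sigma$.
Choose nonzero invariant differentials $\eta_\sigma$ on $E_\sigma$ with $\iota_\sigma^*\eta_\sigma$ independent of $\sigma$, and write $d\log\theta^\sigma(P^\sigma+\cdot\,)=f_\sigma\eta_\sigma$.
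The poles of the function $f_\sigma$ lie in $-P^\sigma+E_\sigma[\fa]$.
Each point $-P^\sigma+R$ with $0\neq R\in E_\sigma[\fa]$ is a pole, the residue being $-1$.
With $X:=\{\sigma:p\nmid\lambda_\sigma\}\neq\emptyset$, we have shown that
\begin{equation}\label{rel}
\sum_{\sigma\in X}\lambda_\sigma\,f_\sigma\circ\iota_\sigma=0\quad\text{in }\bar\F_p[[t]].
\end{equation}

\noindent\textsl{Step 2: reduction to one elliptic curve.}
Let $B$ be the Zariski closure of the image of $(\iota_\sigma):\mathrm{Spec}\,\bar\F_p[[t]]\to\prod_{\sigma\in X}E_\sigma$.
It is integral.
The map $\mathrm{Spec}\,\bar\F_p[[t,t']]\to B\times B$ is dominant, because $\bar\F_p[[t]]\otimes\bar\F_p[[t']]$ embeds in $\bar\F_p[[t,t']]$.
As the $\iota_\sigma$ are $\cO_k$-linear homomorphisms, $B$ is an abelian subvariety stable under $\cO_k$.
Each projection $\mathrm{pr}_\sigma:B\to E_\sigma$ is surjective on tangent spaces, hence smooth and surjective.
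By (\ref{rel}), $\sum\lambda_\sigma f_\sigma\circ\mathrm{pr}_\sigma=0$ on $B$.

Let $B_\sigma$ be the identity component of $\Ker\mathrm{pr}_\sigma$.
The polar divisor of $f_\sigma\circ\mathrm{pr}_\sigma$ consists of translates of $B_\sigma$, so terms with different $B_\sigma$ have no polar component in common.
Fix one of these subvarieties $B'$, and put $X':=\{\sigma\in X:B_\sigma=B'\}$ and $E':=B/B'$.
We obtain separable $\cO_k$-linear isogenies $\alpha_\sigma:E'\to E_\sigma$ such that
\begin{equation}\label{nopole}
\sum_{\sigma\in X'}\lambda_\sigma\,f_\sigma\circ\alpha_\sigma\quad\text{has no pole on }E'.
\end{equation}

\noindent\textsl{Step 3: a pole which cannot cancel.}
As an $\cO_k$-module, $E'(\bar\F_p)\simeq\bigoplus_{v\neq\fp}k_v/\cO_{k_v}$.
Thus $\Ker\alpha_\sigma=E'[\fb_\sigma]$ for an ideal $\fb_\sigma$ prime to $\fp$.
Choose $\sigma\in X'$ with $N\fb_\sigma$ maximal, and $0\neq R\in E_\sigma[\fa]$.
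The generator $-P^\sigma+R$ of $E_\sigma[\ff\fa]$ lifts to a generator $x$ of $E'[\fb_\sigma\ff\fa]$, and $x$ is a pole of $f_\sigma\circ\alpha_\sigma$.
By (\ref{nopole}) there is $\tau\neq\sigma$ in $X'$ with $\alpha_\tau(x)\in-P^\tau+E_\tau[\fa]$.
Then $\fb_\tau\ff\fa$ kills $x$, so $\fb_\sigma\mid\fb_\tau$, and $\fb_\sigma=\fb_\tau$ by maximality.
Therefore $\alpha_\tau=\beta\alpha_\sigma$ for an $\cO_k$-linear isomorphism $\beta:E_\sigma\to E_\tau$, and
\[\beta(P^\sigma)=P^\tau,\qquad\beta\circ\iota_\sigma=\iota_\tau.\]

The commutant of $\cO_k$ in $\mathrm{End}(E_\sigma)$ is $\cO_k$, in the supersingular case too.
So $\Hom_{\cO_k}(E_\sigma,E_\tau)=\cO_k\beta$, and the homomorphisms which lift to $\bar k$ form a submodule $\fc\beta$.
Their degrees are divisible by $N\fc$.
But there are isogenies $E^\sigma\to E^\tau$ of degree prime to any given integer.
Hence $\fc=(1)$, and $\beta$ lifts to an isomorphism $E^\sigma\to E^\tau$.
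The lift sends $P^\sigma$ to $P^\tau$.
It induces $\iota_\tau\iota_\sigma^{-1}$ on formal groups, since reduction is faithful on formal groups of finite height.
So $(E,P+Q_n)^\sigma\simeq(E,P+Q_n)^\tau$ for all $n$.
By the description of the fields of moduli, $\sigma=\tau$, a contradiction.
\Qed

\section{Proof of Theorem \ref{mu}.}\label{sectwo}

\begin{theo}[{Johnson-Leung and Kings, \cite[Theorem 5.2]{JLK}}]\label{JLK}
Let $p$ be any prime.
If $d=2$ and $\#G\notin\fq$, then
\[\lg_\fq(H^1/\La z_{S,\fa})=\lg_\fq H^2+\lg_\fq\La/(j_\fa).\]
\end{theo}

In \cite{JLK} the result is expressed with determinants over the rings $\La_\chi$, for the element $j_\fa^{-1}z_{S,\fa}$ (up to sign).
We have localized it at $\fq$, where $\La$ agrees with one of the $\La_\chi$.
The choice of $S$ is immaterial, since adding a prime $v$ adds $\lg_\fq\cY_v$ to both sides.

\begin{pr}\label{muzero}
If $d=2$ and $p\in\fq$, then $(A_\infty)_\fq=H^2_\fq=0$, and $z_{S,\fa}$ is a basis of $H^1_\fq$ over $\La_\fq$.
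\end{pr}

\Proof
No prime splits completely in $\tilde k$.
By (\ref{unit}), all the $(\cY_v)_\fq$ vanish, and $j_\fa$ and the factors $1-\sigma_v^{-1}$ for $v\notin S$ are units at $\fq$.
Hence
\[H^1_\fq=(\cE_\infty)_\fq=\Ker M_\fq,\qquad H^2_\fq=(A_\infty)_\fq=\Cok M_\fq,\]
and we are free to enlarge $S$.
So let $S$ be the support of $p\fg$, where $\fg$ is prime to $p\fa$, $w_\fg=1$ and $K_\infty\subseteq k(\fg p^\infty)$.
We take for $M$ the image of a matrix attached to $k(\fg p^\infty)$.
By (\ref{seqM}), $y:=j_\fa z_{S,\fa}$ lies in $\Ker M\subseteq\La^{r+1}$.
We claim that $y\notin\fq\La^{r+1}$.

It is enough to check the claim for $K_\infty=k(\fg p^\infty)$.
The ring $\F_p[G]$ is artinian, so there is $\lambda_0\in\Z[G]\setminus p\Z[G]$ with $\lambda_0\fq\subseteq p\La$.
If the claim fails, then $\lambda_0y\in p\La^{r+1}\cap\Ker M=p\Ker M$.
Thus $\lambda z_{S,\fa}\in pH^1$ for $\lambda:=\lambda_0j_\fa\in\Z[G_\infty]$, and $p\nmid\lambda$ because $\sigma_\fa\notin G$.
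Let $\fp\mid p$.
Put $\ff:=\fg$ if $p$ does not split.
If it splits, put $\ff:=\fg\bar\fp^m$, with $m\geq1$ so large that the support of $\lambda$ injects into $\Gal(k(\ff\fp^\infty)/k)$.
The projection of $z_{S,\fa}$ to $k(\ff\fp^n)$ is $\psi_{\ff\fp^n,\fa}$ for all $n\geq1$.
This contradicts Proposition \ref{indep}, and the claim follows.

Now pass to the subfield of $K_\infty$ fixed by the $p$-Sylow subgroup of $G$.
There the local ring is a discrete valuation ring, and $\Ker M_\fq$ has rank one because $A_\infty$ is torsion.
By the claim it is generated by $z_{S,\fa}$, so $\Cok M_\fq=0$ by Theorem \ref{JLK}.
By Nakayama's lemma, $M_\fq$ is surjective for $K_\infty$ as well.
Its kernel is then a free direct summand of rank one, and $y$ is a basis by the claim.
\Qed

This proves the first assertion of Theorem \ref{mu}.
The second follows by a specialization argument in the manner of \cite{Gr}.
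Put $\Gamma':=\Gal(K\tilde k/K)\simeq\Z_p^2$, and let $\tilde H^2$ be the module $H^2$ of $K\tilde k$.
By Proposition \ref{muzero}, $\tilde H^2/p\tilde H^2$ is killed by some nonzero $f\in\F_p[[\Gamma']]$.
Given a $\Z_p$-extension $k_\infty$, let $h$ be a topological generator of $\Gal(K\tilde k/Kk_\infty)$.
Distinct fields $k_\infty$ give distinct prime ideals $(h-1)$ of $\F_p[[\Gamma']]$, so $h-1\nmid f$ with finitely many exceptions.
In that case the module $H^2$ of $Kk_\infty$, which is $\tilde H^2/(h-1)\tilde H^2$, is finitely generated over $\Z_p$.
By (\ref{H2}) and (\ref{H1}), so are $A_\infty$ and the $\cY_v$ for $v\in S$.
Thus $\mu(A_\infty)=0$, and no prime of $S$ splits completely in $k_\infty$.
The equality (\ref{MC}) will follow from Theorem \ref{main} (iii).
\Qed

\begin{pr}\label{minors}
For every $K_\infty$, $S$ and $\fa$, the matrix $M$ can be chosen so that $z_{S,\fa}\in\La^\times\Delta$.
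\end{pr}

\Proof
By the last assertion of Lemma \ref{matrix} we may replace $K_\infty$ by $K_\infty\tilde k$, so $d=2$.
Then $H^2$ is torsion by (\ref{H2}), and $\Delta$ is a basis of $H^1$ over the total ring of fractions of $\La$.
Write $z_{S,\fa}=u\Delta$ with $u$ in that ring.
If $p\notin\fq$, then $u\in\La_\fq^\times$ by (\ref{indexDelta}) and Theorem \ref{JLK}.
If $p\in\fq$, then $M_\fq$ is surjective and $\Delta$ is a basis of $H^1_\fq$, so $u\in\La_\fq^\times$ by Proposition \ref{muzero}.
Since $\La$ is Cohen--Macaulay, $u\in\La^\times$.
The equality holds in $H^1$ by Lemma \ref{torsion} (i).
\Qed

\section{Proof of Theorem \ref{main}.}\label{secmain}

We choose $M$ as in Proposition \ref{minors}.
Fix $\chi$ and a height one prime of $\La_\chi$, and let $\fq$ be its inverse image in $\La$.
If $p\notin\fq$, then $Y$, $Y_\chi$ and $Y^\chi$ have the same localization at $\fq$, for any $\La$-module $Y$.
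If $p\in\fq$, the chosen prime is $(\fu_\chi)$.

The kernel $H$ of $G\to\La_\fq^\times$ is $\Ker\chi$ in the first case, and the prime-to-$p$ part of $\Ker\chi$ in the second.
Thus $\#H\notin\fq$.
The norm and inclusion maps between $K_\infty$ and $K_\infty^H$ preserve elliptic units.
So they identify the localizations at $\fq$ of the modules $A_\infty$, $\cE_\infty$ and $\cC_\infty$ of these two fields, and we may assume $H=1$.

\begin{lm}\label{Yzero}
Assume $H=1$, and let $S$ consist of $S(K_\infty)$ and the primes above $p$.
If $p\notin\fq$, then $(\cY_v)_\fq=0$ for $v\in S(K_\infty)\setminus S(k_\infty)$.
If $p\in\fq$ and $K_\infty$ is admissible, then $(\cY_v)_\fq=0$ for all $v\in S$.
\end{lm}

\Proof
If $1\neq g\in G$ has order not in $\fq$, then $g-1\notin\fq$, because $H=1$.
Taking $g\in I_v$ proves the first assertion, and also the second for those $v$ which split completely in $k_\infty$ (they do not divide $p$, so they are ramified).
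For the other $v$ we have $D_v\not\subseteq G$, and (\ref{unit}) applies.
\Qed

\begin{pr}\label{awayp}
If $p\notin\fq$, then $(\cE_\infty)_\fq$ has rank one and
\[\lg_\fq A_\infty=\lg_\fq(\cE_\infty/\cC_\infty)+\lg_\fq\La_\chi/(t_\chi).\]
\end{pr}

\Proof
Take $H=1$ and $S$ as in Lemma \ref{Yzero}, and $\fa$ as in Lemma \ref{torsion} (ii).
Put $S_0:=S(K_\infty)$ and $y_v:=\lg_\fq\cY_v$.
For $v\mid p$ the group $D_v$ is open, so $y_v$ is finite, and is zero if $d=2$.
For $v\in S_0\setminus S(k_\infty)$ we have $y_v=0$.
If $d=1$, then $S(k_\infty)\subseteq S_f\subseteq S_0$.
Therefore $\sum_{S_f}y_v=\sum_{S_0}y_v$ in all cases, and (\ref{H1}) gives
\begin{equation}\label{first}
\lg_\fq(H^1/\cE_\infty)=\sum_{v\in S_0}y_v-\lg_\fq A_\infty+\lg_\fq A'_\infty.
\end{equation}
By (\ref{H2}), $\lg_\fq H^2$ is finite.
Hence $H^1_\fq$ and $(\cE_\infty)_\fq$ have rank one.
By Proposition \ref{minors}, (\ref{indexDelta}) and Lemma \ref{torsion}, the element $z_{S,\fa}$ is not torsion at $\fq$ and
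\[\lg_\fq(H^1/\La z_{S,\fa})=\lg_\fq H^2+\lg_\fq W.\]
Now $z_{S,\fa}=\prod_{v\in S\setminus S_0}(1-\sigma_v^{-1})z_{S_0,\fa}$, and $Z_\fq=W_\fq\oplus\La_\fq z_{S_0,\fa}$ by Lemma \ref{gen}.
Using (\ref{H2}) we get
\begin{equation}\label{second}
\lg_\fq(H^1/Z)=\lg_\fq H^2-\sum_{v\in S\setminus S_0}y_v=\lg_\fq A'_\infty+\sum_{v\in S_0}y_v-\lg_\fq\Z_p.
\end{equation}
Computing $\lg_\fq(H^1/\cC_\infty)$ from (\ref{first}) and from (\ref{second}), we find
\[\lg_\fq A_\infty=\lg_\fq(\cE_\infty/\cC_\infty)+\lg_\fq\Z_p-\lg_\fq(Z/\cC_\infty).\]
The length $\lg_\fq\Z_p$ is $1$ if $d=1$ and $\fq$ is the augmentation ideal, and is $0$ otherwise.
Proposition \ref{CZ} finishes the proof.
\Qed

As $H^1$ is finitely generated, this shows that $\cE_\infty/\cC_\infty$ is finitely generated and torsion.
It also proves all the equalities of Theorem \ref{main} in $\La_\chi[1/p]$.
It remains to treat the prime $(\fu_\chi)$ for admissible $K_\infty$.

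\begin{pr}\label{atp}
Suppose that $p\in\fq$, that $(\cY_v)_\fq=0$ for all $v\in S$, and that $j_\fa\notin\fq$.
Then
\[(A_\infty)_\fq=\Cok M_\fq,\qquad(\cE_\infty)_\fq=\Ker M_\fq,\qquad(\cC_\infty)_\fq=\La_\fq\Delta\simeq\La_\fq.\]
\end{pr}

\Proof
The first two equalities come from (\ref{H2}), (\ref{H1}) and (\ref{seqM}).
The modules $W$ and $Z/\cC_\infty$ vanish at $\fq$, and $z_{S,\fa}$ differs from $z_{S(K_\infty),\fa}$ by a unit of $\La_\fq$.
So the third follows from Lemma \ref{gen} and Proposition \ref{minors}.
Since $\Cok M_\fq$ is torsion, $\Delta$ has zero annihilator.
\Qed

By Lemmas \ref{torsion} and \ref{Yzero} we may assume that these hypotheses hold.
Put $R:=\La_\fq$, so that $R_\chi$ is the localization of $\La_\chi$ at $(\fu_\chi)$.
If $\mu(A_\infty)=0$, then $M_\fq$ is surjective and $\Delta$ generates its kernel.
So neither side of (\ref{MC}) is divisible by $\fu_\chi$, and (\ref{MC}) holds.
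By Proposition \ref{muzero} this proves (i).

In general, $R$ is flat over $\Z_p[G]$.
Since $\Z_p[G]^\chi\simeq\Z_p(\chi)$ and $\Ext^1_{\Z_p[G]}(\Z_p(\chi),\Z_p[G])=0$, we have $R^\chi\simeq R_\chi$ and $\Ext^1_{\Z_p[G]}(\Z_p(\chi),R)=0$.
Taking $\chi$-parts in Proposition \ref{atp} therefore gives
\[(\cE_\infty/\cC_\infty)_\fq^\chi\simeq\Ker M_{R_\chi}/R_\chi\Delta.\]
By (\ref{smith}) this has the same length as $\Cok M_{R_\chi}=(A_{\infty,\chi})_\fq$, which proves the displayed equality of (iii).

Finally suppose that the $p$-Sylow subgroup of $G$ is generated by an element $g$.
The kernel of $R\to R_\chi$ is then generated by a cyclotomic polynomial in $g$.
On a module of finite length, the $\chi$-part and the $\chi$-quotient are the kernel and the cokernel of this element, so they have equal lengths.
This completes the proof of Theorem \ref{main}.
\Qed

\section{Proof of Theorem \ref{sharp}.}

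Let $k'$ be obtained from $k(\mu_p)$ by adjoining the $p$-th roots of all $\alpha\in k^\times$ for which $\alpha\cO_k$ is the $p$-th power of an ideal.
It is a finite Galois extension of $\Q$, and $k'/k$ is unramified outside $p$.
If a prime $\ell\nmid p$ of $k$ splits completely in $k'$, then $(\cO_k/\ell)^\times\otimes\F_p\simeq\F_p$ injects into the ray class group modulo $\ell$ tensored with $\F_p$.
So there is a character $\lambda_\ell:\Gal(\bar k/k)\to\F_p$ ramified exactly at $\ell$.

One implication of (i) is contained in Theorem \ref{main} (iii).
For the other, suppose that $K_\infty$ is admissible and that $(A_\infty)_\fq\neq0$ for some $\fq\ni p$.
We shall construct an admissible field for which (\ref{MC}) fails.
As in section \ref{secmain}, we may assume that $(\cY_v)_\fq=0$ for all $v\in S$.
By Proposition \ref{atp} and Nakayama's lemma we may then pass to the fixed field of the $p$-Sylow subgroup of $G$.
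Thus $\cO:=\La_\fq$ is a discrete valuation ring with uniformizer $p$.

Let $\Omega:=\La/\fq=\F[[T]]$, let $\K=\cO/p\cO$ be its field of fractions, and let $\rho:\cG_S\to\Omega^\times$ be the tautological character.
Put $V:=\K(\rho^{-1})(1)$ and $V':=\K(\rho)$, with the obvious $\Omega$-lattices $V_0$ and $V'_0$.
The cohomology of $V$ is computed by $M_\K$, so
\[r:=\dim_\K H^2(\cG_S,V)\geq1,\qquad\dim_\K H^1(\cG_S,V)=r+1.\]
Poitou--Tate duality \cite[Chapter 5]{Ne} gives a perfect pairing $\langle\,,\rangle$ between $H^2(\cG_S,V)$ and the compactly supported group $H^1_c(\cG_S,V')$.
The latter embeds in $H^1(\cG_S,V')$, since $\rho$ is nontrivial on $D_v$ for each $v\in S$.
Choose bases $c_0,\dots,c_r$ of $H^1(\cG_S,V)$ and $c'_1,\dots,c'_r$ of $H^1_c(\cG_S,V')$, represented by cocycles with values in $V_0$ and $V'_0$.

Let $\cL$ be the set of primes $\ell\notin S$ which split completely in $k'$ but not in $k_\infty$.
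For $\ell\in\cL$ we have $N\ell\equiv1\bmod p$ and $\rho(\sigma_\ell)\neq1$.
So $V$ and $V'$ have no local cohomology at $\ell$, and adding such primes to $S$ does not change the three spaces above.
We may therefore define
\[b_{ij}(\ell):=\langle\lambda_\ell\cup c_j,c'_i\rangle\in\K\qquad(1\leq i\leq r,\ 0\leq j\leq r).\]

\begin{lm}\label{generic}
The functions $\ell\mapsto b_{ij}(\ell)^{p^e}$ on $\cL$, for all $i$, $j$ and all $e\geq0$, are linearly independent over $\K$.
\end{lm}

\Proof
Let $\sigma_\ell\in\cG_S$ be any Frobenius element at $\ell$.
A compactly supported class is given by a cocycle together with local trivializations.
In $H^1_c(\cG_{S\cup\{\ell\}},V')$, the class $c'_i$ is given by the original integral data and by the trivialization $m:=c'_i(\sigma_\ell)/(\rho(\sigma_\ell)-1)$ at $\ell$.
Its image in the cohomology of $V'/V'_0$ thus comes from $m\in H^0(k_\ell,V'/V'_0)$.
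Since $\lambda_\ell\cup c_j$ has values in $V_0$, the class of $b_{ij}(\ell)$ in $\K/\Omega$ is, up to sign, the local invariant of $\lambda_\ell\cup c_j\cup m$ at $\ell$.
Here $c_j\cup m$ is unramified and $\lambda_\ell$ is ramified.
After scaling $\lambda_\ell$ by an element of $\F_p^\times$, which does not affect the statement, we get
\begin{equation}\label{polar}
b_{ij}(\ell)\equiv\frac{c_j(\sigma_\ell)\,c'_i(\sigma_\ell)}{\rho(\sigma_\ell)-1}\pmod\Omega.
\end{equation}

Suppose that there is a nontrivial relation.
Let $q=p^e$ be the largest exponent in it, and let $a_{ij}$ be the coefficient of $b_{ij}^q$.
Put $U:=\Gal(k_S/k'K_\infty)$.
The complement of $\Gal(k_S/k_\infty)$ is open and dense in $\cG_S$.
So by the \v Cebotarev theorem each $\sigma\in U$ is a limit of elements $\sigma_\ell$ with $\ell\in\cL$.
Multiply the relation by $(\rho(\sigma_\ell)-1)^q$ and pass to the limit using (\ref{polar}).
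We obtain $\beta(\sigma,\sigma)=0$, where
\[\beta(\sigma,\tau):=\sum_{i,j}a_{ij}\,c_j(\sigma)^q\,c'_i(\tau)^q\qquad(\sigma,\tau\in U).\]
As $\beta$ is biadditive, $\beta(\sigma,\tau)=-\beta(\tau,\sigma)$.
Choose $g\in\Gal(k_S/k')$ such that $x:=\rho(g)$ has infinite order.
Replacing $\sigma$ by $g\sigma g^{-1}$ multiplies the left side by $x^{-q}$ and the right side by $x^q$.
Hence $\beta=0$.

On the other hand $g$ is central in $\Gal(k'K_\infty/k)$, and acts on $V$ and $V'$ by scalars different from $1$.
So restriction to $U$ is injective on $H^1(\cG_S,V)$ and on $H^1(\cG_S,V')$.
Therefore the vectors $(c_j(\sigma))_j$ span $\K^{r+1}$ and the vectors $(c'_i(\tau))_i$ span $\K^r$.
The same is true after raising the coordinates to the power $q$.
Thus all the $a_{ij}$ are zero, a contradiction.
\Qed

Let $m\geq1$.
By Lemma \ref{generic}, there are distinct $\ell_1,\dots,\ell_s\in\cL$ such that the vectors
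\begin{equation}\label{vectors}
\big(b_{ij}(\ell_\nu)^{p^e}\big)_{1\leq\nu\leq s}\in\K^s\qquad(\text{all }i,j,\text{ and }0\leq e<m)
\end{equation}
are linearly independent.
Let $L^{(m)}$ be the compositum of $K_\infty$ and of the fields cut out by the $\lambda_{\ell_\nu}$.
It is admissible.
Its Galois group over $k$ is $G_\infty\times\Pi$, where $\Pi\simeq\F_p^s$ has a basis $(g_\nu)$ dual to $(\lambda_{\ell_\nu})$.
The localization of its Iwasawa algebra at the prime above $\fq$ is $R_m:=\cO[\Pi]$, with maximal ideal $(p,I)$, where $I$ is the augmentation ideal.

Proposition \ref{atp} applies to $L^{(m)}$ and $S\cup\{\ell_1,\dots,\ell_s\}$.
Over the local ring $R_m$ we replace the complex by a minimal one,
\[M_m=(x_{ij}):R_m^{r+1}\longrightarrow R_m^r,\qquad x_{ij}\in(p,I),\]
with bases lifting $(c_j)$ and the basis dual to $(c'_i)$.
Specialize it along the map $R_m\to\K[\varepsilon]/(\varepsilon^2)$ given by $g\mapsto1+\lambda_{\ell_\nu}(g)\varepsilon$.
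The differential becomes $\varepsilon$ times the connecting map of the corresponding extension of $V$ by $V$, which is the cup product with $\pm\lambda_{\ell_\nu}$.
Hence
\begin{equation}\label{linear}
x_{ij}\equiv\pm\sum_\nu b_{ij}(\ell_\nu)(g_\nu-1)\pmod{(p,I^2)}.
\end{equation}

The next lemma exploits the fact that divided power algebras in several variables are not coherent, which was observed by Nagpal and Snowden \cite{NS}.

\begin{lm}\label{many}
The minimal number of generators of the $R_m$-module $\Ker M_m$ is unbounded as $m$ varies.
\end{lm}

\Proof
\textsl{Step 1: divided powers.}
Put $\delta(x):=-x^p/p$.
If $x=pa+\sum a_\nu(g_\nu-1)$ with $a,a_\nu\in R_m$, then
\[x^p\equiv\sum a_\nu^p(g_\nu-1)^p\equiv-p\sum a_\nu^p(g_\nu-1)\pmod{(p^2,pI^2)}.\]
So $\delta$ preserves $(p,I)$, and $\delta(x)\equiv\sum a_\nu^p(g_\nu-1)$ modulo $(p,I^2)$.
By (\ref{vectors}) and (\ref{linear}), the iterates $\delta^e(x_{ij})$ with $e<m$ are linearly independent modulo $(p,I^2)$.
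They are therefore among the variables of a presentation $R_m/pR_m=\K[y_1,\dots,y_s]/(y_1^p,\dots,y_s^p)$.

Let $X=(X_{ij})$ be a matrix of $r(r+1)$ indeterminates.
Let $D\subset\Q[X_{ij}]$ be the graded $\Z_{(p)}$-algebra with basis the products of the $X_{ij}^{[n]}:=X_{ij}^n/n!$, and let $D_+$ be its ideal of positive degree.
The algebra $D$ is generated by the $\delta^e(X_{ij})$, and $D/pD$ is the polynomial ring on these elements modulo their $p$-th powers.
Thus $X_{ij}\mapsto x_{ij}$ defines a morphism $D\to R_m$, and $R_m/pR_m$ is free over the finite subalgebra of $D/pD$ generated by the $\delta^e(X_{ij})$ with $e<m$.

Let $R$ be a nonprincipal ultraproduct of the $R_m$.
It is a local $D$-algebra without $p$-torsion, and $D_+$ maps into its maximal ideal.
The ring $R/pR$ is flat over each of the finite subalgebras above, hence over their union $D/pD$.
By the flatness criterion for nilpotent ideals, $R/p^nR$ is flat over $D/p^nD$ for every $n$.
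If every $\Ker M_m$ were generated by $g$ elements, the same would hold for their ultraproduct $\Ker X_R$.
We show that this is not the case.

\medskip
\noindent\textsl{Step 2: the generic kernel.}
Let $N\subseteq D^{r+1}$ be the kernel of $X$, and $\Delta\in N$ the vector of signed minors.
Over $\Q[X_{ij}]$ these minors are coprime and $\Delta$ generates the kernel, so $N/D\Delta$ is a $p$-power torsion module.
Since $X_{ij}X_{ij}^{[p^n-1]}=p^nX_{ij}^{[p^n]}$ and $r\geq1$, the vector
\[p^{-n}\Big(\prod_{i,j}X_{ij}^{[p^n-1]}\Big)\Delta\]
lies in $N$, and its class has order $p^n$.
Hence $N$ is not finitely generated.
Let $\bar N=N/pN$ be its image in $(D/pD)^{r+1}$.
By the graded Nakayama lemma, there are homogeneous $w_0,\dots,w_g\in N$ which are linearly independent in $\bar N/D_+\bar N$.

\medskip
\noindent\textsl{Step 3: transfer to $R$.}
Let $N_n\supseteq\bar N$ be the image in $(D/pD)^{r+1}$ of the kernel of $X$ modulo $p^n$.
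In each degree $X$ is a map of finite free $\Z_{(p)}$-modules, so $N_n=\bar N$ in that degree for large $n$.
We may thus fix $n$ such that the $w_i$ remain independent in $N_n/D_+N_n$.
By flatness, the image in $(R/pR)^{r+1}$ of the kernel of $X_R$ modulo $p^n$ is $N_n\otimes_{D/pD}R/pR$.
If $\K'$ is the residue field of $R$, we get an $R$-linear map
\[\Ker X_R\longrightarrow N_n\otimes_{D/pD}R/pR\longrightarrow(N_n/D_+N_n)\otimes_{\F_p}\K'.\]
It sends $w_0,\dots,w_g$ to independent vectors.
So $\Ker X_R$ is not generated by $g$ elements.
\Qed

Let $\chi$ be a character of $G\times\Pi$, trivial on $\Pi$, with $(R_m)_\chi=\cO$.
We apply Proposition \ref{atp} to $L^{(m)}$.
The exponent of $\fu_\chi$ on the left of (\ref{MC}) is the length of $\Cok(M_m\otimes\cO)$, which is $\lg_\fq A_\infty$ and does not depend on $m$.
The exponent on the right is at least the number of generators of $\Ker M_m$ minus one, because the elliptic units form a cyclic submodule.
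By Lemma \ref{many}, (\ref{MC}) fails for some $L^{(m)}$.
This proves (i).

\medskip
We turn to (ii).
Let $k_\infty$ be anticyclotomic, with layers $k_n$.
Choose $s\geq1$ rational primes different from $p$ whose Frobenius in $k'/\Q$ is complex conjugation.
They remain prime in $k$, and the resulting primes $\ell_1,\dots,\ell_s$ split completely in $k'$ and in $k_\infty$.
Let $K/k$ be the extension of degree $p$ cut out by $\sum\lambda_{\ell_\nu}$, and put $K_\infty:=Kk_\infty$ and $K_n:=Kk_n$.

At least $sp^n$ primes ramify in $K_n/k_n$, and $\cO_{k_n}^\times$ is generated by $p^n$ elements.
Chevalley's ambiguous class number formula gives
\[\#(A_n)_G=\#A_n^G\geq p^{(s-1)p^n-1}\,\#A(k_n),\]
where $A(k_n)$ is the $p$-class group of $k_n$.
The kernel of the norm $(A_n)_G\to A(k_n)$ is killed by $p$, so $(A_n)_G$ has $p$-rank at least $(s-1)p^n-1$.
For large $n$ it is a quotient of $(A_\infty)_G$.
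Hence the exponent of $p$ on the left of (\ref{MC}) is at least $s-1$.

Now let $\fq$ be the height one prime of $\La$ containing $p$, and put $Y:=((\cE_\infty/\cC_\infty)_G)_\fq$.
By Lemma \ref{torsion} and Proposition \ref{awayp}, $(\cE_\infty)_\fq$ is free of rank $p$ over $\Z_p[[T]]_{(p)}$.
So $Y/pY$ has length at most $p$.
Multiplication by $p$ on $Y$ is induced by the norm of $G$.
So $pY$ is a subquotient of the localization at $(p)$ of the module $\cE_\infty/\cC_\infty$ attached to $k_\infty$, which has finite length and does not depend on $K$.
The length of $Y$ is therefore bounded independently of $s$, and (ii) follows.
\Qed

\end{document}
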